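\documentclass[10pt]{amsart}
\usepackage[paper=a4paper,text={150mm,235mm},centering]{geometry}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{problem}{Milnor's Problem}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\fm{\mathfrak{m}}
\def\Hom{\operatorname{Hom}}
\def\sm{\smallsetminus}
\def\nc#1{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Transfinite Milnor invariants for links in the 3-sphere}
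\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Milnor's invariants locate the longitudes of a link in the lower central series of its group. In 1957 Milnor asked what can be learned from the transfinite part of the series. Cha and Orr answered the analogous question for closed 3-manifolds. We answer it for links in $S^3$. For every infinite ordinal $\kappa<\omega^2$ we construct a link with a longitude of infinite order in the $\kappa$th lower central factor of the homology localization of the link group, although no nilpotent quotient of the peripheral system distinguishes the link from a split link. These classes are concordance invariants. They also distinguish links with the same pronilpotent completion, and below $\omega+\omega$ a variant obstructs topological isotopy.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

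Milnor's $\bar\mu$-invariants \cite{Mil57} describe where the longitudes of a link lie in the lower central series of the link group. They generalize the linking number, and by work of Stallings \cite{Sta65} and Casson \cite{Cas75} they do not change under concordance.

The lower central series of a group $G$ continues through all ordinals. One sets $G_1=G$, $G_{\kappa+1}=[G,G_\kappa]$, and $G_\kappa=\bigcap_{\lambda<\kappa}G_\lambda$ when $\kappa$ is a limit. The $\bar\mu$-invariants use only the finite terms, and Milnor asked for more \cite[Problem~(b)]{Mil57}. We paraphrase his question.

\begin{problem}
Obtain nontrivial invariants of links from the transfinite lower central series of the link group.
\end{problem}

Candidates were proposed by Orr \cite{Orr87,Orr89} and Levine \cite{Lev89a,Lev89b}. Levine's work, together with that of Vogel, supplied the homology localization of groups, whose transfinite series is preserved by concordance. Farjoun and Mikhailov showed that the group in which Orr's invariant takes values is infinitely generated \cite{FM18}. None of these papers realizes a nontrivial value by a link.

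There has been more success away from links. Finitely presented groups with long lower central series were found by Levine \cite{Lev91}, closed 3-manifold groups by Cochran and Orr \cite{CoO98}, and a one-relator group of length $\omega^2$ by Mikhailov \cite{Mik16}. Cha and Orr computed a localized 3-manifold group with nontrivial $\omega$th term \cite{CO13}. They then built a theory of transfinite Milnor invariants of closed 3-manifolds, with nontrivial examples at length $\omega$ \cite{CO24}. That paper is our starting point. It leaves open whether transfinite invariants carry new information about links, and how they relate to longitudes \cite[Remark~9.5 and Section~14]{CO24}. Ivanov and Mikhailov obtained related results for 3-manifolds, and asked for a transfinite concordance invariant which separates links with the same pronilpotent completion \cite{IM21}. Stees, who extended the finite theory to links in 3-manifolds, records the existence of nontrivial transfinite invariants of links as open \cite[Section~9.2]{Ste26}.

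\subsection*{Our contribution}

We solve the problem for links in $S^3$. The invariant is the one Milnor used, the class $\bar\mu_\kappa$ of a longitude in the $\kappa$th lower central factor, now taken in the localized link group. Its definition and concordance invariance are routine. The content of the paper is its nontriviality, in the following forms.

\begin{enumerate}[(i)]
\item \emph{Realization.} Every infinite ordinal $\kappa<\omega^2$ is the length of a nonzero invariant of a link whose nilpotent quotients, with their meridians and longitudes, are those of a split link.
\item \emph{The first transfinite quotient.} The peripheral system modulo the $\omega$th term contains concordance information which is absent modulo each finite term.
\item \emph{Beyond the completion.} For every $\kappa<\omega^2$, the invariants distinguish links whose peripheral systems agree modulo the $\kappa$th term. This answers the question of Ivanov and Mikhailov.
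\item \emph{Isotopy.} For $\kappa<\omega+\omega$ the examples are detected by an invariant of topological isotopy, the relation studied in \cite{Mil57}.
\end{enumerate}

The links are built by satellite operations from a closed chain of four rings in a solid torus, the first stage of Antoine's necklace. The meridian of the solid torus can be written as a commutator at each of the four clasps. We arrange that one clasp makes it 2-power torsion in every nilpotent quotient, and that another makes it 3-power torsion. It therefore lies in the $\omega$th term. Nesting the construction moves it $\omega$ steps deeper each time. Explicit triangular representations show that it goes no deeper. An interplay of different primes also underlies the hidden torsion of \cite{CO13}, though the construction there is different.

The classical invariants of our links can be made to vanish up to any prescribed length, but not at all lengths, since we rely on torsion in nilpotent quotients. So we prove nothing about the particular invariants of Orr and Levine, which are defined only when all classical invariants vanish.

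\section{Statements of main results}\label{sec:results}

Links are tame, ordered and oriented, and concordances are topological and locally flat. We write $\pi(L)=\pi_1(S^3\sm L)$, and $L\sqcup U$ for the split union of $L$ and an unknot. Commutators are $[g,h]=ghg^{-1}h^{-1}$. The ordinal $\omega n$ is the sum of $n$ copies of $\omega$, so the infinite ordinals below $\omega^2$ are the $\omega n+k$ with $n\ge1$ and $k\ge0$ finite.

\subsection{Homology localization}

A group homomorphism is \emph{2-connected} if it is bijective on $H_1(-;\Z)$ and surjective on $H_2(-;\Z)$. A group $T$ is \emph{local} if $\Hom(G',T)\to\Hom(G,T)$ is bijective for every 2-connected homomorphism $G\to G'$ of finitely presented groups. It is \emph{$H\Z$-local} if this holds with no finiteness condition. Every group $G$ has a universal homomorphism to a local group, the Vogel--Levine localization $G\to\widehat G$ \cite{Lev89b,Cha08}. It also has a universal homomorphism to an $H\Z$-local group, Bousfield's localization $G\to EG$ \cite{Bou77}. If $G$ is finitely presented and $k$ is finite, then $\widehat G/\widehat G_k=G/G_k$ \cite[Corollary~3.2]{CO24}.

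\subsection{Definition of the invariants}

An element of a group $G$ has \emph{depth $\kappa$} if it lies in $G_\kappa\sm G_{\kappa+1}$.

\begin{definition}
Let $K$ be a component of a link $L$, and let $\pi=\pi(L)$. If the preferred longitude of $K$ maps into $\widehat\pi_\kappa$, we call its class
\[
\bar\mu_\kappa(L;K)\in\widehat\pi_\kappa/\widehat\pi_{\kappa+1}
\]
the \emph{Milnor invariant of length $\kappa$} of the component $K$.
\end{definition}

The class does not depend on a basing, because conjugation acts trivially on this factor. It is defined exactly when the invariants of $K$ of all smaller lengths vanish. If $k$ is finite and all longitudes lie in $\pi_k$, the Magnus coefficients of $\bar\mu_k(L;K)$ are Milnor's numbers with $k+1$ indices, the last of which refers to $K$. This shift of indices follows \cite{CO24}.

Write $L=L'\cup K$. The longitude maps to the class of the loop $K$ in $\pi(L')$, and we will use this class as well.

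\begin{proposition}\label{prop:invariance}
A concordance induces an isomorphism of localized link groups which preserves each meridian--longitude pair up to conjugation. It therefore preserves the invariants $\bar\mu_\kappa(L;K)$. It also preserves the depth of $K$ in $\widehat{\pi(L')}$.
\end{proposition}

The \emph{peripheral system} of a link is its list of meridian--longitude pairs, each taken up to simultaneous conjugation. Links with groups $\pi$ and $G$ are \emph{$\kappa$-equivalent} if some isomorphism $\pi/\pi_\kappa\cong G/G_\kappa$ matches their peripheral systems. The same then holds for $\widehat\pi/\widehat\pi_\kappa$ and $\widehat G/\widehat G_\kappa$ (Section~\ref{sub:local}). For finite $k$, a $k$-equivalence is a $k$-basing in the language of \cite{Ste26}. Links which are $k$-equivalent for all finite $k$ have the same classical $\bar\mu$-invariants.

\subsection{Realization at every length below $\omega^2$}

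\begin{theoremalpha}\label{thm:A}
Let $\omega\le\kappa<\omega^2$, and let $q\ge1$ be an integer. There is a link $L=L'\cup K$ in $S^3$ with the following properties.
\begin{enumerate}
\item The longitude of $K$ lies in $\pi(L)_\kappa$, and $\bar\mu_\kappa(L;K)$ has infinite order. The class of $K$ has depth $\kappa$ in $\widehat{\pi(L')}$.
\item For every finite $k$, the link $L$ is $k$-equivalent to $L'\sqcup U$.
\item All Milnor numbers of $L$ with at most $q$ indices vanish.
\end{enumerate}
\end{theoremalpha}

The links are constructed in Section~\ref{sec:chains}. The smallest, for $\kappa=\omega$ and $q=1$, has eleven components. Parts (2) and (3) are proved in Section~\ref{sec:finite}, and part (1) in Section~\ref{sec:transfinite}.

\subsection{Information in the transfinite quotients}

At a limit ordinal, the difference between $L$ and the split link is already visible modulo the $\kappa$th term.

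\begin{theoremalpha}\label{thm:B}
Let $L$ be the link of Theorem~\ref{thm:A} for $\kappa=\omega n$. Put $\pi=\pi(L)$ and $G=\pi(L'\sqcup U)$. No isomorphism $\widehat\pi/\widehat\pi_\kappa\cong\widehat G/\widehat G_\kappa$ matches the peripheral systems.
\end{theoremalpha}

For $\kappa=\omega$, then, $L$ is $k$-equivalent to $L'\sqcup U$ for every finite $k$, but no link concordant to $L$ is $\omega$-equivalent to $L'\sqcup U$. The next result says that no quotient below $\omega^2$ exhausts the information.

\begin{theoremalpha}\label{thm:C}
For every $\kappa<\omega^2$ there are a link $L'$ and knots $K_1,K_2,\ldots$ in its complement with the following properties.
\begin{enumerate}
\item Each $L'\cup K_m$ is $\kappa$-equivalent to $L'\sqcup U$.
\item For each $m$, the invariant $\bar\mu_\lambda(L'\cup K_m;K_m)$ is defined and nonzero for some $\lambda$ with $\kappa\le\lambda<\omega^2$.
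\item The depths of the $K_m$ in $\widehat{\pi(L')}$ increase strictly, with supremum $\omega^2$.
\end{enumerate}
In particular these links are pairwise not concordant, and the lower central series of $\widehat{\pi(L')}$ decreases strictly at every ordinal below $\omega^2$.
\end{theoremalpha}

When $\kappa\ge\omega$, all of these links have the same pronilpotent completion, with the same peripheral system.

\subsection{Topological isotopy}

An \emph{$I$-equivalence} is a concordance in which the annuli are only required to be topologically embedded. The trace of a topological isotopy, possibly through wild links, is an example.

\begin{theoremalpha}\label{thm:D}
The depth of $K$ in $E\pi(L')$ is an invariant of the $I$-equivalence class of $L'\cup K$. For the link of Theorem~\ref{thm:A} with $\kappa=\omega+k$, this depth is $\kappa$. Hence that link is neither $I$-equivalent nor topologically isotopic to $L'\sqcup U$.
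\end{theoremalpha}

Theorems~\ref{thm:B}, \ref{thm:C} and~\ref{thm:D} are proved in Section~\ref{sec:further}.

\section{Local groups and the lower central series}\label{sec:algebra}

This section collects the algebraic tools. The first subsection serves to bound depth from above, and the second to bound it from below.

\subsection{Local groups}\label{sub:local}

A homomorphism from $G$ to a local group $T$ extends over $\widehat G$, and the extension sends $\widehat G_\kappa$ into $T_\kappa$. So the depth of an element in $\widehat G$ lies between its depth in $G$ and the depth of its image in $T$. The same holds for $EG$ if $T$ is $H\Z$-local.

The group $\cL_\kappa G=\widehat G/\widehat G_\kappa$ is local \cite[Lemma~3.5]{CO24}. Thus $G\to\cL_\kappa G$ is the universal homomorphism to a local group with trivial $\kappa$th term. In particular $\cL_\kappa G=\cL_\kappa(G/G_\kappa)$.

We use the following criterion (\cite{Cha08}; see also \cite[Theorem~3.4]{CO24}). Consider finite systems of equations $x_i=w_i(x_1,\dots,x_r)$, $1\le i\le r$, with coefficients in $T$, in which every variable has exponent sum zero in every $w_i$. Then $T$ is local if and only if each such system has exactly one solution in $T$. The next lemma is a version of results in \cite[Appendix~A]{CO13}.

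\begin{lemma}\label{lem:extension}
Let $N$ be an abelian normal subgroup of $T$ with $T/N$ local. Suppose that $N$ is a module over an abelian group $A$, that $T$ acts on $N$ through a homomorphism $T\to A$, and that every element of $\Z A$ of augmentation one acts bijectively on $N$. Then $T$ is local.
\end{lemma}

\begin{proof}
Given a system as above, lift its unique solution in $T/N$ to elements $g_i\in T$. Any solution in $T$ has the form $x_i=n_ig_i$ with $n_i\in N$. Moving the $n_j$ to the left in $w_i$ turns the system into the linear system $(1-J)n=b$. Here $b_i=w_i(g_1,\dots,g_r)g_i^{-1}\in N$, and $J_{ij}\in\Z A$ is the image of the Fox derivative $\partial w_i/\partial x_j$. The augmentation of $J_{ij}$ is an exponent sum, hence zero. So $\det(1-J)$ has augmentation one, and $1-J$ is bijective on $N^r$.
\end{proof}

For a module $N$ over a group $H$ with augmentation ideal $I$, define $I^\kappa N$ by $I^{\kappa+1}N=I\cdot I^\kappa N$ and by intersection at limits. Call $N$ \emph{separated} if $I^\omega N=0$. If $N/N'$ has a filtration with $n$ separated quotients, then $I^{\omega n}N\subset N'$. For finite $k$ we have $(N\rtimes H)_{k+1}=I^kN\rtimes H_{k+1}$, since $h-1\in I^k$ for $h\in H_k$. Therefore
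\begin{equation}\label{eq:semidirect}
(N\rtimes H)_\kappa=I^\kappa N\qquad\text{if $H_\omega=1$ and $\kappa\ge\omega$.}
\end{equation}

\begin{lemma}\label{lem:krull}
Let $R$ be a commutative Noetherian local ring with maximal ideal $\fm$. Suppose $H$ acts on $R^d$ by triangular matrices with diagonal entries in $1+\fm$. Then $R^d$ is separated, and $H_\omega$ acts trivially on it.
\end{lemma}

\begin{proof}
Elements of $I$ act by matrices which are strictly triangular modulo $\fm$. So $I^{dk}R^d\subset\fm^kR^d$, and Krull's intersection theorem applies. If $h\in H_\omega$, then $(h-1)R^d\subset I^\omega R^d=0$.
\end{proof}

\subsection{Playing two primes against each other}

The three subgroups lemma gives $[G_\kappa,G_k]\subset G_{\kappa+k}$ for every ordinal $\kappa$, by induction on the finite number $k$. Consequently
\begin{equation}\label{eq:omega}
[G_\kappa,G_\omega]\subset G_{\kappa+\omega}.
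\end{equation}

Let $p$ be a prime. Call $g\in G$ \emph{$p$-primary} if its image in every nilpotent quotient of $G$ has $p$-power order. Homomorphisms preserve this property. In a nilpotent group, the elements of $p$-power order form a normal subgroup, and $p$th roots are unique in the quotient by this subgroup. So in a nilpotent group
\begin{equation}\label{eq:roots}
\text{if $[a,u^{p^e}]=1$, then $[a,u]$ has $p$-power order.}
\end{equation}

\begin{lemma}\label{lem:two-primes}
Suppose $z=[a,u]=[a,v]$ in $G$, where $a\in G_\kappa$, $u$ is $2$-primary and $v$ is $3$-primary. Then $z\in G_{\kappa+\omega}$.
\end{lemma}

\begin{proof}
Fix a finite $k\geq 1$ and work modulo $G_{\kappa+k}$. Then $G_\kappa$ lies in the $k$th term of the upper central series, so $G_\kappa$ and $u$ generate a nilpotent group. Some power $u^{2^e}$ lies in $G_k$ and hence commutes with $a$. By \eqref{eq:roots}, the order of $z$ is a power of $2$. In the same way it is a power of $3$. So $z\in G_{\kappa+k}$.
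\end{proof}

\section{Invariance under concordance and isotopy}\label{sec:invariance}

The arguments in this section are standard, and go back to \cite{Sta65}.

\begin{proof}[Proof of Proposition~\ref{prop:invariance}]
The exterior of a concordance is a compact 4-manifold, so its fundamental group is finitely presented. By Alexander duality, the inclusions of the two link exteriors are homology equivalences. They are therefore 2-connected on fundamental groups, and induce isomorphisms on localizations. The boundary of a tubular neighborhood of each annulus shows that the two meridian--longitude pairs are conjugate. For the last assertion, apply this to the concordance of $L'$. In its exterior, the remaining annulus is a free homotopy of $K$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:D}]
Let $\mathcal A\subset S^3\times[0,1]$ be the union of the annuli which belong to $L'$. Alexander duality applies to arbitrary closed subsets, so the inclusion of either end into $(S^3\times[0,1])\sm\mathcal A$ is still a homology equivalence. The functor $E$ turns every 2-connected homomorphism into an isomorphism. Once more, the remaining annulus is a free homotopy of $K$.
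\end{proof}

\section{Chains in a solid torus}\label{sec:chains}

In this section we construct the links and show that the longitude of $K$ lies in $\pi(L)_\kappa$.

\subsection{Patterns}

A \emph{pattern} is a link $P$ in the interior of a solid torus $V$, together with a meridian $z$ and a longitude $y$ on $\partial V$. Put $\Pi(P)=\pi_1(V\sm P)$. We regard $V$ as the exterior of an unknot $K\subset S^3$, the \emph{axis}, with meridian $y$ and preferred longitude $z$, and we write $L(P)=P\cup K$. Thus
\[
\pi(L(P))=\Pi(P),\qquad \pi(P)=\Pi(P)/\nc y,
\]
and $z$ represents $K$ in $\pi(P)$. The core of $V$ is a pattern, denoted $O$.

Let $J$ be a component of a link or of a pattern, with a meridian $c$ and a parallel $\ell$. To \emph{substitute $P$ for $J$ along $(c,\ell)$} is to replace a tubular neighborhood of $J$ with $V$, so that $z=c$ and $y=\ell$. The ambient manifold does not change, and it will not matter whether the gluing preserves orientation. The new group is the pushout of the old group and $\Pi(P)$ over $\Z^2$.

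We say that $P$ \emph{realizes} a pair $(g,h)$ in a group $T$ if some homomorphism $\Pi(P)\to T$ sends $(z,y)$ to $(g,h)$. The core $O$ realizes every commuting pair.

\subsection{The group of a chain}

Draw unit circles in the plane with centers $(3i/2,0)$, $i\in\Z$. Consecutive circles cross twice. Let the circle of odd index pass over at the upper crossing, and the circle of even index at the lower one. This is an infinite chain in $D^2\times\mathbb R$. For even $r$, its quotient by the shift $i\mapsto i+r$ is a pattern $C_r$ with $r$ components. We take $y$ to be the longitude which runs above the diagram. The pattern $C_2$ is the Bing double.

In the diagram each circle consists of a long arc, which contains both of its overcrossings, and a short arc. Let $c_i$ be the Wirtinger generator of the long arc of the $i$th circle.

\begin{lemma}\label{lem:chain}
The group $\Pi(C_r)$ has generators $y$, $z$, $c_i$ $(i\in\Z)$ and relations
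\begin{equation}\label{eq:chain}
c_{i+r}=yc_iy^{-1}\ \text{ for all $i$},\qquad z=[c_i,c_{i-1}]=[c_i,c_{i+1}]\ \text{ for odd $i$}.
\end{equation}
The $i$th component has meridian $c_i$ and, up to inversion, preferred longitude $\ell_i=c_{i-1}^{-1}c_{i+1}$.
\end{lemma}

\begin{proof}
Orient all circles in the same sense, chosen so that for each circle $z$ is the generator of the top arc times the inverse of the generator of the bottom arc. The Wirtinger relations then say that the generator of the $i$th short arc equals both $c_{i-1}c_ic_{i-1}^{-1}$ and $c_{i+1}c_ic_{i+1}^{-1}$. The top arc is long for odd $i$ and short for even $i$. Eliminating the short arcs gives the second family of relations as a presentation for the infinite chain. The shift acts as conjugation by $y$. The formula for $\ell_i$ is read from the two undercrossings of the $i$th circle, which has no self-crossings.
\end{proof}

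Let $C(Q_1,\dots,Q_r)$ be the pattern obtained from $C_r$ by substituting $Q_i$ for the $i$th component along $(c_i,\ell_i)$. To give a homomorphism from its group to $T$, it suffices to solve \eqref{eq:chain} in $T$ so that each $Q_i$ realizes $(c_i,\ell_i)$. For instance:
\begin{equation}\label{eq:bing}
\parbox{0.85\textwidth}{If $Q$ and $Q'$ realize $(g,1)$ and $(g',1)$, and $h$ commutes with $g$ and $g'$, then $C(Q,Q')$ realizes $([g,g'],h)$.}
\end{equation}

\subsection{Construction of the links}

Put $P_1=O$. Whenever $P_\kappa$ has been defined, put
\[
P_{\kappa+1}=C(O,P_\kappa).
\]
For finite $k$, the link $L(P_k)$ is a Brunnian link with $k+1$ components, obtained from the Hopf link by repeated Bing doubling. This is the familiar way to realize classical Milnor invariants \cite{Coc90}.

Fix the integer $q$ of Theorem~\ref{thm:A}, and let $p\in\{2,3\}$. The $(2,2p)$ torus link $J\cup J'$ has group $\langle x,t\mid[x,t^p]\rangle$. Here $x$ is a meridian of $J$, the element $t$ is a product of meridians of $J$ and $J'$, and $t^p$ is a parallel of $J$. Join two small meridional disks of $J$ by a band, so as to obtain an embedded disk which misses $J'$ and whose boundary represents $x\cdot tx^{-1}t^{-1}=[x,t]$. With this unknot as axis, $J\cup J'$ becomes a pattern. Substitute $P_q$ for $J$ along $(x,t^p)$, and call the result $S_p$. The last step has no effect when $q=1$; it is needed only for Theorem~\ref{thm:A}(3).

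Let $\zeta_p=e^{2\pi\sqrt{-1}/p}$, and let $t$ act on $\Z[\zeta_p]$ as multiplication by $\zeta_p$.

\begin{lemma}\label{lem:seed}
The element $z$ is $p$-primary in $\pi(S_p)=\Pi(S_p)/\nc y$. In the group $\Z[\zeta_p]\rtimes\langle t\rangle$, the pattern $S_p$ realizes $(\alpha_p,1)$, where $\alpha_p=-(\zeta_p-1)^q\in\Z[\zeta_p]$.
\end{lemma}

\begin{proof}
The group $\pi(S_p)$ is the pushout of $\langle x,t\mid[x,t^p]\rangle$ and $\Pi(P_q)$, and in it $z=[x,t]$. The first assertion follows from \eqref{eq:roots}. By \eqref{eq:bing} and induction on $q$, the pattern $P_q$ realizes $((\zeta_p-1)^{q-1},h)$ for every central element $h$, in particular for $h=t^p$. So $x\mapsto(\zeta_p-1)^{q-1}$, $t\mapsto t$ extends over $\pi(S_p)$. It sends $[x,t]$ to $\alpha_p$.
\end{proof}

Now define
\begin{equation}\label{eq:patterns}
D_p=C(S_p,S_p),\qquad P_\omega=C(O,D_2,O,D_3),\qquad P_{\omega(n+1)}=C(P_{\omega n},S_2,P_{\omega n},S_3)
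\end{equation}
for $n\ge1$. This defines $P_\kappa$ for all $\kappa<\omega^2$. \emph{The link of Theorem~\ref{thm:A} is $L=L(P_\kappa)$, with $L'=P_\kappa$ and $K$ the axis.}

\subsection{The longitude is deep}

Lemma~\ref{lem:seed} controls $z$ only after $y$ has been killed. The pattern $D_p$ removes this restriction.

\begin{lemma}\label{lem:D}
The elements $c_1$, $c_2$ and $z=[c_1,c_2]$ are $p$-primary in $\Pi(D_p)$.
\end{lemma}

\begin{proof}
Let $\cN$ be a nilpotent quotient of $\Pi(D_p)$, and let $N$ be the normal closure of $c_1$ and $c_2$ in $\cN$. The elements $\ell_1=y^{-1}c_2^{-1}yc_2$ and $\ell_2=c_1^{-1}yc_1y^{-1}$ lie in $[N,\cN]$. So both homomorphisms $\Pi(S_p)\to\cN/[N,\cN]$ factor through $\pi(S_p)$. By Lemma~\ref{lem:seed}, $N/[N,\cN]$ is a finite $p$-group. Each factor of the series $N\supset[N,\cN]\supset[[N,\cN],\cN]\supset\cdots$ after the first is a quotient of the tensor product of the preceding factor with $H_1(\cN)$. The series terminates, so $N$ is a $p$-group.
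\end{proof}

\begin{proposition}\label{prop:lower}
For every $\kappa<\omega^2$, we have $z\in\Pi(P_\kappa)_\kappa$.
\end{proposition}

\begin{proof}
We use induction on $\kappa$, and write $\Pi$ for the group under consideration. For $P_{\kappa+1}$ we have $c_2\in\Pi_\kappa$, so $z=[c_1,c_2]\in\Pi_{\kappa+1}$.

In the remaining cases $z=[c_3,c_2]=[c_3,c_4]$. For $P_\omega$, Lemma~\ref{lem:D} says that $c_2$ is 2-primary and $c_4$ is 3-primary. Lemma~\ref{lem:two-primes} gives $z\in\Pi_{1+\omega}=\Pi_\omega$.

For $P_{\omega(n+1)}$, the elements $c_1$, $c_3$ and $c_5=yc_1y^{-1}$ lie in $\Pi_{\omega n}$. Hence $\ell_2=c_1^{-1}c_3$ and $\ell_4=c_3^{-1}c_5$ are trivial in every nilpotent quotient. By Lemma~\ref{lem:seed}, $c_2$ is 2-primary and $c_4$ is 3-primary. Lemma~\ref{lem:two-primes} gives $z\in\Pi_{\omega n+\omega}$.
\end{proof}

\section{The examples: invariants of finite length}\label{sec:finite}

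In this section we prove parts (2) and (3) of Theorem~\ref{thm:A}. Let $k\ge2$ be finite. Call patterns $P$ and $P'$ $k$-equivalent if $L(P)$ and $L(P')$ are. A pattern is \emph{split} if it lies in a ball in $V$, and \emph{trivial} if it is also an unlink.

\begin{lemma}\label{lem:substitute}
Substituting $k$-equivalent patterns for a component gives $k$-equivalent links.
\end{lemma}

\begin{proof}
After a conjugation, the isomorphism $\Pi(P)/\Pi(P)_k\cong\Pi(P')/\Pi(P')_k$ preserves $(z,y)$. The $k$th lower central quotient of a pushout does not change if one of its groups is replaced with its own $k$th lower central quotient. So we obtain an isomorphism for the new links, which matches a meridian and a parallel of each component up to conjugation. It matches the preferred longitudes too, since these are singled out among the parallels by their homology classes.
\end{proof}

\begin{lemma}\label{lem:base}
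The links $L(P_\omega)$ and $P_\omega\sqcup U$ are $k$-equivalent.
\end{lemma}

\begin{proof}
Denote the pairs $(z,y)$ in $\Pi(D_2)$ and $\Pi(D_3)$ by $(u,y_2)$ and $(v,y_3)$. For $i\in\Z$, let $\Gamma(i)$ be generated by these two groups and by elements $a$, $b$, $y$, subject to
\[
[a,u]=[b,u]=[b,v]=[a_i,v]=1,\qquad y_2=a^{-1}b,\qquad y_3=b^{-1}a_i,
\]
where $a_i=y^iay^{-i}$. Mark in $\Gamma(i)$ the meridian--longitude pairs of the components of $D_2$ and $D_3$, and the pairs
\[
(a,\,y^{-i}v^{-1}y^iu),\qquad(b,\,u^{-1}v),\qquad(y,1).
\]
By Lemma~\ref{lem:chain}, with $(c_1,c_2,c_3,c_4)=(a,u,b,v)$, the marked groups $\Gamma(1)$ and $\Gamma(0)$ are the groups of $L(P_\omega)$ and $P_\omega\sqcup U$ modulo the element $[c_1,c_2]$. This element dies in nilpotent quotients by Proposition~\ref{prop:lower}. Finitely generated nilpotent groups are Hopfian. So it suffices to find, for all $i$ and $j$, an epimorphism
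\[
\phi\colon\Gamma(i)\longrightarrow\cN=\Gamma(j)/\Gamma(j)_k
\]
which preserves the marked pairs up to conjugation.

Let $\Delta_p$ be the finite normal subgroup of $\cN$ formed by the elements of $p$-power order. As $\cN$ is nilpotent, conjugation by $y$ has $p$-power order on $\Delta_p$. Hence we can write $i-j=m+n$, where $y^m$ centralizes $\Delta_2$ and $y^n$ centralizes $\Delta_3$.

The group $\Pi(D_p)$ is generated by $y_p$ and two copies of $\Pi(S_p)$. In its relations, $y_p$ occurs only in conjugates of the two chain generators, and these map into $\Delta_p$ by Lemma~\ref{lem:D}. So we may alter the natural homomorphism $\Pi(D_p)\to\cN$ by sending $y_p$ to any element with the same action on $\Delta_p$, while keeping it fixed on both copies of $\Pi(S_p)$. This changes neither the image of $z$ nor the images of the marked pairs.

Define $\phi(a)=a$, $\phi(y)=y$ and $\phi(b)=y^mby^{-m}$. On $\Pi(D_2)$, use the alteration with $y_2\mapsto a^{-1}y^mby^{-m}$. On $\Pi(D_3)$, use the alteration with $y_3\mapsto b^{-1}a_{j+n}$, followed by conjugation by $y^m$. Then
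\[
\phi(u)=u,\qquad\phi(v)=y^mvy^{-m},\qquad\phi(y_2)=\phi(a^{-1}b),\qquad\phi(y_3)=\phi(b^{-1}a_i).
\]
The four commutator relations are respected, because $y^m$ commutes with $u$ and $y^n$ centralizes $\Delta_3$. For the same reasons,
\[
\phi(y^{-i}v^{-1}y^iu)=y^{-j}v^{-1}y^ju,\qquad\phi(u^{-1}v)=y^m(u^{-1}v)y^{-m}.
\]
So $\phi$ preserves the marked pairs up to conjugation. It is surjective on $H_1$, hence surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(2)]
If some $Q_i$ is split, then $C(Q_1,\dots,Q_r)$ is split, since $V$ has a meridional disk meeting only the $i$th component of $C_r$. By Lemmas~\ref{lem:substitute} and~\ref{lem:base} and induction, each $P_\kappa$ with $\kappa\ge\omega$ is $k$-equivalent to a split pattern $P'$. Killing the meridian of the axis shows that $P_\kappa$ and $P'$ are also $k$-equivalent as links in $S^3$. Thus $L(P_\kappa)$ is $k$-equivalent to $L(P')=P'\sqcup U$, which is $k$-equivalent to $P_\kappa\sqcup U$.
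\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(3)]
We may assume $q\ge2$. By Milnor's theorem, the Milnor numbers of a link with at most $q$ indices vanish if and only if the link is $q$-equivalent to an unlink (\cite{Mil57}; see \cite[Theorem~9.4]{CO24}). They vanish for $L(P_q)$, which is Brunnian with $q+1$ components. So $P_q$ is $q$-equivalent to a trivial pattern. By Lemma~\ref{lem:substitute}, so is $S_p$, because $J'$ and the axis form an unlink. Finally, $C(Q_1,\dots,Q_r)$ is trivial if $Q_i$ is trivial for even $i$, and is trivial or $O$ for odd $i$. By induction, $D_p$ and all $P_\kappa$ with $\kappa\ge\omega$ are $q$-equivalent to trivial patterns.
\end{proof}

\section{The examples: invariants of transfinite length}\label{sec:transfinite}

In this section we prove Theorem~\ref{thm:A}(1). Fix $n\ge1$. We will construct a local group $T=M\rtimes H$, bound its lower central series, and represent $\pi(P_{\omega n+k})$ in it. The groups of the patterns $S_p$ will map to $H$, and the meridians of the nested solid tori containing the $P_{\omega j}$ will map to vectors in $M$.

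\subsection{A group of characters}

Let $\Sigma=\{1,\dots,n\}\times\{2,3\}$. An index $i=(j,p)$ refers to the prime $p$ at the $j$th stage of \eqref{eq:patterns}. Let $A$ be the free abelian group with basis $\{t_i\}_{i\in\Sigma}$, and let $\T=\Hom(A,\C^\times)$.

Choose algebraically independent positive real numbers $\tau_{ii'}$, one for each ordered pair $i\ne i'$. For $p=2,3$, choose a homomorphism $\eta_p$ from $\Q$ to the divisible group of $p$-power roots of unity with $\eta_p(1)=\zeta_p$. For $i=(j,p)$ and $r\in\Q$, define $\chi_i^r\in\T$ by
\[
\chi_i^r(t_i)=\eta_p(r),\qquad\chi_i^r(t_{i'})=\tau_{ii'}^{\,r}\quad(i'\ne i).
\]
Write $\chi_i=\chi_i^1$. The products $\prod_i\chi_i^{r_i}$ form a divisible subgroup $X\subset\T$. The property in the next lemma is the usual condition on characters in link concordance; compare \cite{Lev94}. What we need is a whole group of characters having it.

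\begin{lemma}\label{lem:characters}
If $\chi\in X$, and $s\in\Z A$ has augmentation one, then $\chi(s)\ne0$.
\end{lemma}

\begin{proof}
Write $\chi=\prod\chi_i^{r_i}$. If all $r_i$ vanish, then $\chi(s)=1$.

Suppose exactly one $r_i$ is nonzero. Then $\eta=\chi(t_i)$ is a root of unity of prime power order, and the other values $\chi(t_{i'})$ are algebraically independent. If $\chi(s)=0$, then $s$ also vanishes at the point with $t_i=\eta$ and all other coordinates $1$. But its value there is congruent to $1$ modulo the proper ideal $(\eta-1)$ of $\Z[\eta]$.

If at least two $r_i$ are nonzero, each $\chi(t_{i'})$ is a root of unity times a nontrivial monomial, with rational exponents, in the numbers $\tau_{ii'}$, $i\neq i'$. Different $i'$ use disjoint sets of these numbers. So the $\chi(t_{i'})$ are algebraically independent, and $\chi$ is injective on $\Z A$.
\end{proof}

Regard the elements of $A$ as functions on $\T$. In the field $\C(\T)$ of rational functions, let $\cO$ be the ring of functions which are regular at every point of $X$. Let $\fm\subset\cO$ be the ideal of functions vanishing at the trivial character. For $\chi\in X$ and an integer $e\ge1$, let $\cO(\chi,e)$ be $\cO$ with $g\in A$ acting as multiplication by $\chi(g)g^e$.

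\begin{lemma}\label{lem:O}
The module $\cO(\chi,e)$ is separated, and each $s\in\Z A$ of augmentation one acts on it as a unit of $\cO$.
\end{lemma}

\begin{proof}
An element $s\in\Z A$ acts as the function $\xi\mapsto(\chi\xi^e)(s)$. If $s$ has augmentation one, this function has no zero on $X$, by Lemma~\ref{lem:characters}. Since $X$ is divisible, $\chi\xi^e=1$ for some $\xi\in X$. The elements of $I^k\cO(\chi,e)$ vanish to order at least $k$ at $\xi$.
\end{proof}

\subsection{The group $H$}

Let $i=(j,p)$. Let $R_i\subset\C$ be the localization of the Laurent polynomial ring $\chi_i(\Z A)=\Z[\zeta_p][\tau_{ii'}^{\pm1}:i'\neq i]$ at the maximal ideal generated by $\zeta_p-1$ and the $\tau_{ii'}-1$. It is a Noetherian local ring. Denote its maximal ideal by $\fm_i$, and note that $\chi_i(A)\subset1+\fm_i$.

Put $\nu_i=2$ if $j=1$, and $\nu_i=1$ otherwise. Let $W_i$ be the complex vector space with basis $e_i^0,\dots,e_i^{\nu_i}$, where $e_i^d$ has degree $d$. Let $g\in A$ act by
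\[
g\,e_i^d=\chi_i(g)^{d-\nu_i}e_i^d.
\]
Let $B_i$ be the group of automorphisms of $W_i$ which add to each basis vector an $R_i$-linear combination of the basis vectors of higher degree. It is normalized by $A$. Define
\[
B=\prod_{i\in\Sigma}B_i,\qquad H=B\rtimes A,
\]
and write $h\mapsto\bar h$ for the projection $H\to A$. The group $H$ acts on $W_i$, with $B_{i'}$ acting trivially for $i'\ne i$.

By Lemma~\ref{lem:krull}, $H_\omega=1$. The group $B$ has a finite series of normal subgroups of $H$ whose factors are copies of the $R_i$, with $H$ acting through $\chi_i$ or $\chi_i^2$. Elements of $\Z A$ of augmentation one act on these factors as elements of $1+\fm_i$. Abelian groups are local, so $H$ is local by Lemma~\ref{lem:extension}.

For $1\le d\le\nu_i$ and $\alpha\in R_i$, let $\varepsilon_i^d(\alpha)\in B_i$ add $\alpha e_i^d$ to $e_i^{d-1}$ and fix the other basis vectors. Then $t_i\varepsilon_i^d(\alpha)t_i^{-1}=\varepsilon_i^d(\zeta_p\alpha)$. By Lemma~\ref{lem:seed},
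\begin{equation}\label{eq:seed}
S_p\text{ realizes }(\varepsilon_i^d(\alpha_p),1)\text{ in }H.
\end{equation}
Put
\[
u_i=\begin{cases}[\varepsilon_i^1(\alpha_p),\varepsilon_i^2(\alpha_p)]&\text{if }j=1,\\ \varepsilon_i^1(\alpha_p)&\text{if }j\ge2,\end{cases}
\qquad\qquad f_i=(1-u_i)e_i^0.
\]
The vector $f_i$ is a nonzero multiple of $e_i^{\nu_i}$, and is fixed by $H$.

\subsection{The module $M$}

Consider the $H$-modules
\[
\widetilde W=\bigotimes_{j=1}^n(W_{j,2}\oplus W_{j,3}),\qquad
\overline W=\bigotimes_{j=1}^n\frac{W_{j,2}\oplus W_{j,3}}{\C(f_{j,2}-f_{j,3})},
\]
graded by total degree. The group $A$ preserves degree, and for $b\in B$ the operator $b-1$ sends a homogeneous vector to a sum of vectors of higher degree. The kernel of $\widetilde W\to\overline W$ is a graded submodule with no elements of degree zero. Let $W$ be the quotient of $\widetilde W$ by the part of this kernel in degrees at least two.

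Thus $W$ agrees with $\widetilde W$ in degrees $0$ and $1$, and with $\overline W$ in higher degrees. The kernel $Z$ of $W\to\overline W$ is a submodule concentrated in degree one, so $B$ acts trivially on $Z$. Choose a homogeneous basis of $W$ consisting of images of tensor products of the vectors $e_i^d$. In degrees $0$ and $1$ it contains all such products. The group $A$ acts on each basis vector $\beta$ by a character $\chi_\beta\in X$.

Put $e_j=e_{j,2}^0+e_{j,3}^0$, and let $f_j$ stand for either $f_{j,2}$ or $f_{j,3}$. For $0\le j\le n$, define
\[
w_j=f_1\otimes\dots\otimes f_j\otimes e_{j+1}\otimes\dots\otimes e_n\in W.
\]
For $j\ge1$ this vector has degree $j+1\ge2$, so it is well defined. By construction,
\begin{equation}\label{eq:step}
(1-u_{j,2})w_{j-1}=(1-u_{j,3})w_{j-1}=w_j\qquad(1\le j\le n).
\end{equation}
The vector $f=w_n$ is nonzero, is fixed by $H$, and spans the top degree $n+1$.

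Let $H$ act on $\cO W=\cO\otimes_\C W$ by $h(\varphi\otimes w)=\bar h\varphi\otimes hw$. We define $M$ by imposing integrality conditions in degrees $0$ and $1$.

A basis vector $\beta$ of degree one has exactly one factor of the form $e_i^1$. Replacing it with $e_i^0$ gives a basis vector $\beta^0$ of degree zero, and $\chi_\beta=\chi_i\chi_{\beta^0}$. The functions $\chi_\beta(t_{i'})t_{i'}$, $i'\in\Sigma$, are algebraically independent over $\C$, so together with their inverses they generate a Laurent polynomial ring over $R_i$. Let $R_\beta\subset\C(\T)$ be its localization at the maximal ideal generated by $\fm_i$ and the elements $\chi_\beta(t_{i'})t_{i'}-1$. This is a Noetherian local ring. Define
\[
M=\{w\in\cO W\mid\text{the coefficients of $\beta^0$ and $\beta$ in $w$ lie in $R_\beta$, for all $\beta$ of degree one}\}.
\]
An element $bg\in H$, with $b\in B$ and $g\in A$, acts on the coefficients of $\beta^0$ and $\beta$ by a matrix
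\begin{equation}\label{eq:matrix}
\begin{pmatrix}1&0\\ \alpha&1\end{pmatrix}
\begin{pmatrix}\chi_i(g)^{-1}\chi_\beta(g)g&0\\0&\chi_\beta(g)g\end{pmatrix},\qquad\alpha\in R_i.
\end{equation}
Its entries lie in $R_\beta$, and its diagonal entries are congruent to $1$ modulo the maximal ideal. In particular $M$ is an $H$-submodule. It contains $w_0$, whose coefficients are $0$ and $1$. It contains all of $\cO W$ in degrees at least two.

Let $M^d$ be the part of $M$ in degrees at least $d$, so that $M^{n+1}=\cO f$. The group $H$ acts on $M^d/M^{d+1}$ through $A$.

\begin{lemma}\label{lem:M}
\leavevmode
\begin{enumerate}
\item Every $s\in\Z A$ of augmentation one acts bijectively on each $M^d/M^{d+1}$.
\item The modules $M/M^2$ and $M^d/M^{d+1}$, $d\ge2$, are separated.
\end{enumerate}
\end{lemma}

\begin{proof}
For $d\ge2$, the module $M^d/M^{d+1}$ is a direct sum of modules $\cO(\chi,1)$, and Lemma~\ref{lem:O} gives both assertions. For $d\le1$ it is a direct sum, over the basis vectors of degree $d$, of intersections of $\cO$ with some of the rings $R_\beta$. On such a summand $s$ acts as multiplication by a function. This function is a unit of $\cO$ by Lemma~\ref{lem:O}, and a unit of each $R_\beta$ involved by \eqref{eq:matrix}. This proves (1).

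Every basis vector of degree zero has the form $\beta^0$. So $M/M^2$ embeds in $\bigoplus_\beta R_\beta^2$, which is separated by \eqref{eq:matrix} and Lemma~\ref{lem:krull}.
\end{proof}

\begin{proposition}\label{prop:T}
The group $T=M\rtimes H$ is local, and $T_{\omega n+k}\subset\fm^kf$ for every finite $k\ge0$. In particular $T_{\omega(n+1)}=1$.
\end{proposition}

\begin{proof}
Locality follows from Lemmas~\ref{lem:extension} and~\ref{lem:M}(1). The filtration $M\supset M^2\supset\dots\supset M^{n+1}$ has $n$ separated quotients, so $I^{\omega n}M\subset\cO f$. On $\cO f$, the ideal $I$ acts by elements of $\fm$. Now apply \eqref{eq:semidirect}.
\end{proof}

\subsection{The representation}

In $T$ we have $[w,h]=(1-h)w$ and $[h,w]=(h-1)w$ for $w\in M$ and $h\in H$. Fix one of the basis elements $t_i$ of $A$, and call it $t$.

\begin{proposition}\label{prop:rep}
The pattern $P_{\omega n+k}$ realizes $((t-1)^kf,1)$ in $T$.
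\end{proposition}

\begin{proof}
By \eqref{eq:bing}, it suffices to treat $k=0$. Put $h_j=u_{j,2}^{-1}u_{j,3}$, and let $Y_j\subset B$ be generated by $h_{j+1},\dots,h_n$. The element $h_j$ acts only on the $j$th tensor factor, and it fixes $e_j$ modulo $f_{j,2}-f_{j,3}$. So $Y_j$ fixes the images of $w_0,\dots,w_j$ in $\overline W$. It follows that each $h\in Y_j$ fixes $w_1,\dots,w_j$ and satisfies $hw_0-w_0\in Z$. It also commutes with $u_{j,2}$ and $u_{j,3}$.

We show, by induction on $j=1,\dots,n$, that \emph{$P_{\omega j}$ realizes $(w_j,h)$ for every $h\in Y_j$.} On the group of the outermost chain $C_4$, put
\[
c_1=c_3=w_{j-1},\qquad c_2=u_{j,2},\qquad c_4=u_{j,3},\qquad y=h,\qquad z=w_j.
\]
Then $c_0=u_{j,3}$ and $c_5=w_{j-1}+\delta$. Here $\delta=hw_{j-1}-w_{j-1}\in M$ is zero if $j\ge2$, and lies in $Z$ if $j=1$. By \eqref{eq:step}, the commutator relations in \eqref{eq:chain} hold for $i=1$ and $i=3$. The others follow by conjugation, since $h$ fixes $w_j$. The longitudes are
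\[
\ell_1=h_j^{-1},\qquad\ell_2=1,\qquad\ell_3=h_j,\qquad\ell_4=\delta.
\]
It remains to check that the four substituted patterns realize the pairs $(c_i,\ell_i)$.

Let $j=1$. The two copies of $O$ impose no condition. Since $\delta\in Z$ commutes with $B$, \eqref{eq:bing} and \eqref{eq:seed} show that $D_2$ realizes $(u_{1,2},1)$ and $D_3$ realizes $(u_{1,3},\delta)$.

Let $j\ge2$. By \eqref{eq:seed}, $S_p$ realizes $(u_{j,p},1)$. Since $h_j\in Y_{j-1}$, the pattern $P_{\omega(j-1)}$ realizes $(w_{j-1},h_j^{\pm1})$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1)]
Let $\kappa=\omega n+k$. The longitude $z$ of $K$ lies in $\pi(L)_\kappa$ by Proposition~\ref{prop:lower}. The homomorphism of Proposition~\ref{prop:rep} kills $y$, so it factors as $\pi(L)\to\pi(L')\to T$. It sends $z^r$ to $r(t-1)^kf$. For $r\ne0$ this is not in $\fm^{k+1}f$, hence not in $T_{\kappa+1}$ by Proposition~\ref{prop:T}. As $T$ is local, $z^r$ lies outside the $(\kappa+1)$st term of both $\widehat{\pi(L)}$ and $\widehat{\pi(L')}$.
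\end{proof}

\section{Transfinite quotients, completions and isotopy}\label{sec:further}

We keep the notation of Section~\ref{sec:transfinite}. Let $\Gamma=\pi(P_{\omega n})$, and let $\rho\colon\Gamma\to T$ be the homomorphism of Proposition~\ref{prop:rep}, so that $\rho(z)=f$.

\subsection{Proof of Theorem~\ref{thm:B}}

Here $\kappa=\omega n$, $\pi=\Pi(P_\kappa)$ and $G=\Gamma*\langle y\rangle$. Suppose that an isomorphism $\phi\colon\cL_\kappa\pi\to\cL_\kappa G$ matches the peripheral systems. We will find a cohomology class of the exterior of $L$ which is nonzero on exactly one boundary torus.

Both $\pi$ and $G$ become $\Gamma$ when $y$ is killed. By the universal property of $\cL_\kappa$, the map $\phi$ induces an automorphism of $\cL_\kappa\Gamma$, which preserves the peripheral system of $L'$. This automorphism extends to an automorphism of $\cL_\kappa G$ fixing $y$. After composing with its inverse, we may assume that $\phi$ commutes with the projections to $\cL_\kappa\Gamma$.

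Let $N=M/\fm f$, and let $F=\C f\subset N$, a trivial $H$-module. Let a generator $\sigma$ of an infinite cyclic group act on $N\oplus N$ by $\sigma(w,w')=(w,w+w')$. Put
\[
T'=(N\oplus N)\rtimes(H\times\langle\sigma\rangle),\qquad Q=T'/(F\oplus F).
\]
By Lemmas~\ref{lem:extension} and~\ref{lem:M}(1), $Q$ is local. If $N'$ is a separated $H$-module, then $N'\oplus N'$ is separated over $H\times\langle\sigma\rangle$, because $\sigma$ is central and $(\sigma-1)^2$ acts as zero. So $Q_\kappa=1$, by Lemma~\ref{lem:M}(2) and \eqref{eq:semidirect}. The group $(N/F)\rtimes H$ has the same two properties.

Define $\rho'\colon G\to T'$ by using $\rho$ to map $\Gamma$ into $(N\oplus0)\rtimes H$, and by sending $y$ to $\sigma$. The maps $\phi$ and $\rho'$ give a homomorphism $\pi\to\cL_\kappa G\to Q$. We also have the homomorphism $\pi\to\Gamma\to N\rtimes H$ given by $\rho$. By our normalization of $\phi$, the two agree in $(N/F)\rtimes H$. The groups $Q$ and $N\rtimes H$ are quotients of $T'$ by normal subgroups with intersection $0\oplus F$, and $(N/F)\rtimes H$ is the quotient by their product. So the two homomorphisms combine to give
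\[
\gamma\colon\pi\longrightarrow T'/(0\oplus F).
\]

The subgroup $0\oplus F\cong\C$ is central in $T'$. Pull the class of this central extension back along $\gamma$ to a class in $H^2(S^3\sm L;\C)$. Up to sign, its value on a boundary torus is the commutator of lifts to $T'$ of the images of the meridian $\mu$ and longitude $\lambda$. Since $\phi$ matches peripheral systems, these lifts are simultaneously conjugate to $\rho'(\mu)c$ and $\rho'(\lambda)c'$. Here $c,c'\in F\oplus F$, and $(\mu,\lambda)$ now denotes the corresponding pair for $L'\sqcup U$.

For a component of $L'$ the lifts commute, as $\rho'(\Gamma)$ centralizes $F\oplus F$. For $K$ they are conjugate to $\sigma c$ and $c'$. The first coordinate of $c'$ is $f$, since the longitude of $K$ maps to the central element $f$ of $N\rtimes H$. So their commutator is $(\sigma-1)c'=(0,f)\ne0$. This is impossible, because the sum of the boundary tori is null-homologous in the exterior of $L$. \qed

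\subsection{Proof of Theorem~\ref{thm:C}}

Choose $n\ge1$ with $\omega n\ge\kappa$. Take a two-component unlink, with meridians $c$ and $c'$ generating its group. For $m\ge1$, let $K_m$ be a knot in its complement representing
\[
[c,[c,\dots,[c,c']\dots]]\qquad(m\text{ copies of }c).
\]
Crossing changes of $K_m$ with itself do not affect this class, so we take $K_m$ unknotted in $S^3$. Substitute $P_{\omega n}$ for both components of the unlink, along their preferred longitudes, and call the result $L'$. Then $\pi(L')=\Gamma*\Gamma$, and $c$, $c'$ are the two copies of $z$.

By Proposition~\ref{prop:lower}, the meridians of the two substituted solid tori lie in $\pi(L'\cup K_m)_{\omega n}$. Killing them turns the group of the original three-component link into $\pi(K_m)=\Z$. All three longitudes vanish there, since the linking numbers are zero. So killing them in $\pi(L'\cup K_m)$ gives
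\[
(\Gamma/\nc z)*(\Gamma/\nc z)*\Z,
\]
with a peripheral system which does not depend on $m$. The same computation applies to $L'\sqcup U$. This proves (1), and shows that the longitude of $K_m$ lies in $\pi(L'\cup K_m)_{\omega n}$.

By \eqref{eq:omega}, the class of $K_m$ lies in $\pi(L')_{\omega(m+1)}$. We claim that it has depth less than $\omega^2$ in $\widehat{\pi(L')}$. The claim implies (2), and it implies (3) after passing to a subsequence.

Let $T$ act on $\cO W$ through $H$. Extend this to an $\cO$-linear action on $\cO W\oplus\cO\mathbf 1$, where $H$ fixes the new basis vector $\mathbf 1$, and $w\in M$ sends it to $\mathbf 1+w$. Taking tensor products over $\cO$, put
\[
N=\cO W\otimes(\cO W\oplus\cO\mathbf 1)^{\otimes m},\qquad T''=N\rtimes T.
\]
The module $N$ has a finite filtration with quotients of the form $\cO(\chi,e)$, where $\chi\in X$ and $1\le e\le m+1$. By Lemmas~\ref{lem:extension} and~\ref{lem:O} and Proposition~\ref{prop:T}, the group $T''$ is local, and $T''_{\omega r}=1$ for some finite $r$.

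Map $\Gamma*\Gamma$ to $T''$ as follows. On the first factor use $\rho$. On the second use $\rho$ followed by the homomorphism $T\to T''$ given by $(w,h)\mapsto(w\otimes\mathbf 1^{\otimes m},h)$. Then $c$ maps to $f\in T$, and $c'$ maps to $f\otimes\mathbf 1^{\otimes m}\in N$. So $K_m$ maps to
\[
(c-1)^m(f\otimes\mathbf 1^{\otimes m})=m!\,f^{\otimes(m+1)}\ne0.
\]
This proves the claim. The links are pairwise not concordant by Proposition~\ref{prop:invariance}. The last assertion holds because a lower central series is constant from the first point at which two consecutive terms agree. \qed

\subsection{Proof of Theorem~\ref{thm:D}}

Invariance was shown in Section~\ref{sec:invariance}, and the class $z$ of $K$ lies in $\pi(L')_{\omega+k}$. It remains to find a homomorphism from $\pi(L')$ to an $H\Z$-local group with trivial $(\omega+k+1)$st term which does not kill $z$. We use a $p$-adic version of the case $n=1$ of Section~\ref{sec:transfinite}.

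Let $\mathcal R_p$ be the ring of $p$-adic integers with $\zeta_p$ adjoined. Let $N_p$ be the free $\mathcal R_p$-module with basis $e_p^0,e_p^1,e_p^2$. Let $H_p$ be the group of its automorphisms which fix $e_p^2$, preserve the span of $e_p^1$ and $e_p^2$, and have diagonal entries congruent to $1$ modulo $\zeta_p-1$. This is a pro-$p$ group. It contains the matrices $\varepsilon^1(\alpha)$, $\varepsilon^2(\alpha)$ and $\operatorname{diag}(\zeta_p^{-2},\zeta_p^{-1},1)$. By Lemma~\ref{lem:seed} and \eqref{eq:bing}, $D_p$ realizes $(u_p,1)$ in $H_p$, where $u_p=[\varepsilon^1(\alpha_p),\varepsilon^2(\alpha_p)]$. The vector $f_p=(1-u_p)e_p^0$ is a nonzero multiple of $e_p^2$. Put
\[
N=(N_2\oplus N_3)/\Z(f_2-f_3),
\]
and let $F\subset N$ be the image of $\mathcal R_2e_2^2\oplus\mathcal R_3e_3^2$. The common image $f\in F$ of $f_2$ and $f_3$ is nonzero.

Let $\Lambda=\Z[s^{\pm1}]/(s-1)^{k+1}$, and define
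\[
G=(\Lambda\otimes_\Z N)\rtimes(H_2\times H_3\times\langle s\rangle).
\]
The quotient $G/(\Lambda\otimes F)$ is the inverse limit of the groups obtained by reducing $\mathcal R_2$ modulo $2^r$ and $\mathcal R_3$ modulo $3^r$. Each of these is a semidirect product of $\langle s\rangle$ with the direct product of a finite 2-group and a finite 3-group, and $s$ acts on the $p$-group with $p$-power order. So each is nilpotent. The group $G$ is obtained from this inverse limit by $k+1$ central extensions, given by the subgroups $(s-1)^j\Lambda\otimes F$. Hence $G_{\omega+k+1}=1$. The class of $H\Z$-local groups contains the trivial group and is closed under central extensions and inverse limits \cite{Bou77}, so $G$ is $H\Z$-local.

The assignment $c_1=c_3=e_2^0+e_3^0$, $c_2=u_2$, $c_4=u_3$, $y=1$ solves \eqref{eq:chain} with $z=f$ and $\ell_2=\ell_4=1$. So $P_\omega$ realizes $(f,1)$ in $G$. By \eqref{eq:bing}, $P_{\omega+k}$ realizes $((s-1)^k\otimes f,1)$, and $(s-1)^k\otimes f\ne0$. \qed

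\section{Questions}

We end with some problems left open by the construction.

\begin{enumerate}
\item Does some link in $S^3$ have a nonzero Milnor invariant of length at least $\omega^2$?
\end{enumerate}

Each chain in our construction adds at most $\omega$ to the depth, so a different mechanism would be needed.

\begin{enumerate}[resume]
\item What is the least number of components of a link with a nonzero invariant of infinite length? Can two components suffice?
\item Can a component of a link have depth at least $\omega+\omega$, and yet be nontrivial, in the $H\Z$-localization of the group of the other components?
\item Is there an infinite ordinal $\kappa$, and a pair of links in $S^3$, whose localized peripheral systems agree modulo the $\kappa$th term but not modulo the $(\kappa+1)$st?
\end{enumerate}

The last question concerns the relative invariants of \cite{CO24} and \cite{Ste26}, which compare two towers of quotients one step at a time. For the pair in Theorem~\ref{thm:B} with $\kappa=\omega$, the first disagreement occurs at a limit ordinal.

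\begin{thebibliography}{Lev89b}

\bibitem[Bou77]{Bou77} A.~K. Bousfield, \emph{Homological localization towers for groups and $\Pi$-modules}, Mem. Amer. Math. Soc. \textbf{10} (1977), no.~186.

\bibitem[Cas75]{Cas75} A.~J. Casson, \emph{Link cobordism and Milnor's invariant}, Bull. London Math. Soc. \textbf{7} (1975), 39--40.

\bibitem[Cha08]{Cha08} J.~C. Cha, \emph{Injectivity theorems and algebraic closures of groups with coefficients}, Proc. London Math. Soc. \textbf{96} (2008), 227--250.

\bibitem[CO13]{CO13} J.~C. Cha and K.~E. Orr, \emph{Hidden torsion, 3-manifolds, and homology cobordism}, J. Topol. \textbf{6} (2013), 490--512.

\bibitem[CO24]{CO24} J.~C. Cha and K.~E. Orr, \emph{Transfinite Milnor invariants for 3-manifolds}, J. Eur. Math. Soc. \textbf{26} (2024), 2971--3046; arXiv:2002.03208.

\bibitem[Coc90]{Coc90} T.~D. Cochran, \emph{Derivatives of links: Milnor's concordance invariants and Massey's products}, Mem. Amer. Math. Soc. \textbf{84} (1990), no.~427.

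\bibitem[CoO98]{CoO98} T.~D. Cochran and K.~E. Orr, \emph{Stability of lower central series of compact 3-manifold groups}, Topology \textbf{37} (1998), 497--526.

\bibitem[FM18]{FM18} E.~D. Farjoun and R.~Mikhailov, \emph{On the third homotopy group of Orr's space}, Algebr. Geom. Topol. \textbf{18} (2018), 569--582.

\bibitem[IM21]{IM21} S.~O. Ivanov and R.~Mikhailov, \emph{Right exact group completion as a transfinite invariant of homology equivalence}, Algebr. Geom. Topol. \textbf{21} (2021); arXiv:1909.10181.

\bibitem[Lev89a]{Lev89a} J.~P. Levine, \emph{Link concordance and algebraic closure of groups}, Comment. Math. Helv. \textbf{64} (1989), 236--255.

\bibitem[Lev89b]{Lev89b} J.~P. Levine, \emph{Link concordance and algebraic closure, II}, Invent. Math. \textbf{96} (1989), 571--592.

\bibitem[Lev91]{Lev91} J.~P. Levine, \emph{Finitely-presented groups with long lower central series}, Israel J. Math. \textbf{73} (1991), 57--64.

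\bibitem[Lev94]{Lev94} J.~P. Levine, \emph{Link invariants via the eta invariant}, Comment. Math. Helv. \textbf{69} (1994), 82--119.

\bibitem[Mik16]{Mik16} R.~Mikhailov, \emph{A one-relator group with long lower central series}, Forum Math. \textbf{28} (2016); arXiv:1406.2550.

\bibitem[Mil57]{Mil57} J.~Milnor, \emph{Isotopy of links}, Algebraic geometry and topology. A symposium in honor of S.~Lefschetz, Princeton Univ. Press, 1957, 280--306.

\bibitem[Orr87]{Orr87} K.~E. Orr, \emph{New link invariants and applications}, Comment. Math. Helv. \textbf{62} (1987), 542--560.

\bibitem[Orr89]{Orr89} K.~E. Orr, \emph{Homotopy invariants of links}, Invent. Math. \textbf{95} (1989), 379--394.

\bibitem[Sta65]{Sta65} J.~Stallings, \emph{Homology and central series of groups}, J. Algebra \textbf{2} (1965), 170--181.

\bibitem[Ste26]{Ste26} R.~Stees, \emph{Milnor's invariants for knots and links in closed orientable 3-manifolds}, Geom. Topol. \textbf{30} (2026), 983--1050; arXiv:2310.10918.

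\end{thebibliography}

\end{document}
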